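\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\s}{{\rm S}}
\newcommand{\rr}{{\rm R}}
\newcommand{\h}{{\cal H}}
\newcommand{\hc}{{\cal H}_{\rm code}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\nb}{{\cal N}}
\newcommand{\mm}{{\mathfrak M}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Obar}{\overline{O}}
\newcommand{\scalprod}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{Dynamics of Self-Correcting Quantum Memories\\ at Fixed Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a register of $N$ qubits with a stabilizer Hamiltonian whose
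excitations are extended objects, such as the four-dimensional toric code.
The register is weakly perturbed and coupled to a thermal reservoir, and the
two evolve under their joint Hamiltonian dynamics.

We prove that a quantum state written into the logical qubits of the
equilibrium state survives for a time exponential in the linear size of the
register. This holds below a temperature and a coupling strength that do not
depend on $N$. The perturbation need not have any symmetry, and it may have
summable long-range tails. For bounded couplings the reservoir is arbitrary.
Linear couplings to Bose fields are covered as well. We also show that the
topological order of the four-dimensional toric code at positive temperature
is stable under these interactions.

The proof estimates the Liouville operator on the logical observables, using
a Peierls bound derived from the KMS condition. It involves no master equation
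and no expansion in the coupling.
\end{abstract}

\section{Introduction}

{\bf Description of the problem.\ }
A quantum memory is {\it self-correcting} if, left in contact with a heat bath
at a fixed positive temperature, it keeps a qubit for a time that grows without
bound with its size. The main candidates are registers $\s$ of $N$ qubits with
Hamiltonian
\begin{equation}
H_\s=\sum_c \tfrac12(1-G_c),
\label{HS}
\end{equation}
where the {\it checks} $G_c$ are commuting products of a few Pauli matrices.
Information is kept in the ground space $\hc$. The standard example is the toric
code on a four-dimensional periodic lattice of side $n$ \cite{DKLP}. It has
$N=6n^4$ qubits, six logical qubits, and excitations that are closed loops.

The proofs that this code is self-correcting \cite{AHHH,CLBT} rest on two
idealizations. The Hamiltonian is exactly \eqref{HS}, and the reservoir is
replaced by a Markovian master equation. That equation is derived by letting the
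coupling tend to zero at fixed $N$ \cite{Da}. Self-correction, however, is a
statement about large $N$ and exponentially long times at a {\it fixed} coupling.
The problem we solve is whether it persists when both idealizations are dropped.

We consider the total Hamiltonian
\begin{equation}
H=H_\s+H_\rr+v,\qquad
v=\sum_P P\otimes B_P+\sum_\alpha S_\alpha\otimes\phi_\alpha .
\label{v}
\end{equation}
Here $H_\rr$ generates the dynamics of a reservoir $\rr$ at temperature
$1/\beta$. The first sum runs over the nontrivial tensor products $P$ of Pauli
matrices, and the $B_P$ are bounded self-adjoint operators of $\rr$. Scalar
$B_P$ describe static imperfections of $H_\s$. In the second sum, $S_\alpha$
runs over the $3N$ single-qubit matrices $S_j^x,S_j^y,S_j^z$, and the
$\phi_\alpha$ are Bose field operators. The interaction is weak {\it per qubit},
so its total size grows with $N$.

\bigskip
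{\bf Discussion of main results.\ }
We describe the results for the four-dimensional toric code. The general class
of codes is defined in Section \ref{results}. Let $\omega$ be the equilibrium
state of the coupled system $\s+\rr$. We assume that the temperature and the
interaction per qubit lie below certain constants, independent of $n$.

\smallskip
{\bf Excitations in equilibrium.\ }
For a set $C$ of checks, let $Q_C$ be the projection onto the states in which
all checks of $C$ are violated. We show in Theorem \ref{thm1} that
\begin{equation}
\omega(Q_C)\le\delta^{|C|}\qquad\mbox{for all $C$},
\label{intro1}
\end{equation}
where $\delta$ is a small constant. Thus long loops are exponentially rare.

\smallskip
{\bf Decoherence rates.\ }
A decoder splits the register into logical qubits and syndrome variables.
Starting from $\omega$, we overwrite the logical qubits with an input state, let
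$\s+\rr$ evolve for a time $t$, and decode. This defines a channel $\Lambda_t$.
We show in Theorem \ref{thm2} that, for a constant $c>0$, large $n$ and all $t$,
\begin{equation}
\|\Lambda_t-{\rm id}\|_\diamond\le 2|t|\,\e^{-cn}.
\label{intro2}
\end{equation}
The estimate has the following features.
\begin{itemize}
\item[-] {\it Dependence on $N$:} The decoherence rate is at most
$\exp(-c'N^{1/4})$. This includes collective couplings
$\sum_jS_j^z\otimes B+\sum_jS_j^x\otimes B_1$ with $\|B\|,\|B_1\|$ small but
independent of $N$.
\item[-] {\it Reservoir:} For bounded couplings we use only that $\rr$ has an
equilibrium state. It may be interacting, shared by all qubits, and have
correlations that do not decay in space or time.
\item[-] {\it Perturbation:} It need not commute with the checks or have finite
range.
\item[-] {\it Temperature:} The admissible coupling does not shrink as
$\beta\to\infty$.
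\end{itemize}
Two further consequences of \eqref{intro1} are the slow relaxation of every
local Markovian dynamics that preserves the perturbed Gibbs state (Theorem
\ref{thm3}) and the stability of thermal topological order (Theorem \ref{thm4}).

\smallskip
{\bf Method.\ }
Our setting resembles the approach to the decoherence of registers taken by Merkli, Berman
and Sigal \cite{MBS}, whose representation of initial states we use in Theorem \ref{thm2}(3). One represents the dynamics by a Liouville operator that
annihilates a reference vector $\Omega$, and one obtains initial states by
acting on $\Omega$. Decay rates, and their dependence on $N$, are then read off
from the action of this operator on the vectors $A\Omega$, where $A$ is an
observable of the register. In \cite{MBS}, $\Omega$ is a product vector and all
resonances are located by complex deformation, which requires couplings of order
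$1/N$ or less. We take for $\Omega$ the coupled equilibrium vector and estimate
only the widths associated with the logical observables. For this no deformation
is needed, but \eqref{intro1} is.

For $v=0$, the bound \eqref{intro1} is Peierls' argument: a Pauli operator on a
surface spanning a loop removes the loop and lowers the energy by its length.
For $v\ne0$, the same operator changes the sign of terms of $v$ all over the
surface, at a cost that can be proportional to the {\it area}. We multiply it by
a sign computed by the decoder. The new operator commutes with a term of $v$ at
distance $r$ from the loop, unless there is an excitation of size of order $r$
near that term. We then need to know that this second excitation is unlikely
given the first, which is an estimate of the type we are trying to prove. We
obtain it by choosing the set $C$ that violates \eqref{intro1} the most.

\medskip
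\noindent{\bf Remarks.\ }
1. As in \cite{AHHH,CLBT}, the non-logical variables start in equilibrium, and
writing and reading are ideal operations on the register. We also treat initial
states bounded by a multiple of $\omega$. We make no claim about a bare ground
state of $H_\s$ to which $v$ is applied suddenly.

2. Our constants are explicit but far from realistic values.

\medskip
{\bf Literature.\ }
Self-correction of the four-dimensional toric code was proposed in \cite{DKLP}
and proved for Markovian dynamics in \cite{AHHH,CLBT}; see \cite{BLPSW} for a
review. The dressed logical observables that we use come from those proofs.
Relaxation within a logical sector is studied in \cite{BGL}, and a
three-dimensional memory is constructed in \cite{BDL}. These works concern
unperturbed Hamiltonians and Markovian dynamics. We have not examined whether
the code of \cite{BDL} satisfies our assumptions.

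Stability of the spectral gap of codes under perturbations is proved in
\cite{BHM}. It does not control states of positive energy density, and
\cite{PKSC} gives weak perturbations that quickly destroy some passive memories.
The closest results at positive temperature are \cite{RPBK,YL1}, on perturbed
models with energy barriers proportional to $N$. There the barrier dominates the
norm of the entire perturbation. In our case the barrier is of order $N^{1/4}$
and does not. Peierls bounds for quantum perturbations of {\it classical} models
are given in \cite{BKU,DFF,YL2}. For {\it active} error correction, Hamiltonian
noise is treated in \cite{AKP,NP}. To our knowledge, \eqref{intro2} is the first
exponential lifetime bound for a passive quantum memory on a Euclidean lattice
that holds for general weak perturbations, or for the exact dynamics with a
reservoir at fixed coupling.

Our proof uses the energy--entropy inequality of Roepstorff, Araki and Sewell
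\cite{Ro,AS}. Conditioning on an extremal set is a device known in
combinatorics, for instance from work on sunflowers \cite{ALWZ}.

\section{Results}
\label{results}

A {\it Pauli string} $P$ is a tensor product of Pauli matrices and identities.
It acts nontrivially on a set $\supp P$ of $|P|$ qubits. The checks are
commuting Pauli strings, up to signs, whose common $+1$ eigenspace $\hc$ is
nonzero. We write $\partial P$ for the set of checks that anticommute with $P$.
Sets of this form are called {\it syndromes}. They form a group under symmetric
difference, which we denote by $+$. Let $\Pi_\sigma$ project onto the subspace
on which exactly the checks of the syndrome $\sigma$ equal $-1$. Then
\begin{equation}
\sum_\sigma\Pi_\sigma=1,\quad H_\s\Pi_\sigma=|\sigma|\Pi_\sigma,\quad
P\Pi_\sigma=\Pi_{\sigma+\partial P}P,\quad Q_C=\sum_{\sigma\supset C}\Pi_\sigma .
\end{equation}
Qubits and checks are located at the sites of a connected graph with distance
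$d$. Two checks are {\it adjacent} if their distance is at most one. This defines
connected sets of checks, and the {\it components} of a syndrome. We assume the
following.
\begin{itemize}
\item[{\bf (A1)}] There are integers $a\ge2$ and $\ell\ge1$ with these
properties.

(a) The graph has degree at most $a$ and at most $a^\ell$ sites. Each site
carries at most $a$ qubits and at most $a$ checks. Each check acts on qubits at
distance at most one from it.

(b) If $\gamma$ is a component of a syndrome and $|\gamma|\le\ell$, then
$\gamma=\partial R_\gamma$ for a Pauli string $R_\gamma$ supported within
distance $a|\gamma|$ of every check of $\gamma$.

(c) If $\partial P=\emptyset$ and $P$ is supported in a ball of radius $r$, with
$1\le r\le2a\ell$, then $P$ is, up to a phase, a product of checks located in
the concentric ball of radius $ar$.
\end{itemize}
We treat two kinds of reservoirs.
\begin{itemize}
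\item[(I)] $\rr$ is any $W^*$-dynamical system, finite or infinitely extended,
with a faithful normal $\beta$-KMS state. The $B_P$ belong to its algebra, and
$\phi_\alpha=0$.
\item[(II)] $\rr$ is a Bose field with any finite number of modes,
$H_\rr=\sum_m\nu_ma_m^*a_m$, $\nu_m>0$. The $B_P$ are real numbers, and
$\phi_\alpha=2^{-1/2}\sum_mg_{\alpha m}(a_m^*+a_m)$ with real $g_{\alpha m}$.
\end{itemize}
The strength of the interaction is measured by a number $0<\lambda<1$.
\begin{itemize}
\item[{\bf (A2)}] For every qubit $j$,
$\ \sum_{\{P:\ j\in\supp P\}}\lambda^{-|P|}\|B_P\|\le1$.
\item[{\bf (A3)}] In case (II), the imaginary-time correlation function
$$
\Delta_{\alpha\alpha'}(s)=\sum_mg_{\alpha m}g_{\alpha'm}
\frac{\cosh((\beta/2-s)\nu_m)}{2\sinh(\beta\nu_m/2)}
$$
satisfies, for every $\alpha$,
$$
\sum_{\alpha'}|\Delta_{\alpha\alpha'}(0)|\le\lambda^2,\qquad
\sum_{\alpha'}\int_0^\beta|\Delta_{\alpha\alpha'}(s)|\,\dd s\le\lambda .
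$$
\end{itemize}

\noindent{\bf Remarks.\ }
1. Condition (A1)(b) expresses that excitations are extended. It fails for the
two-dimensional toric code. Condition (A1)(c) is a local topological order
condition of the kind used in \cite{BHM}. It fails for the Ising model. In
Appendix \ref{apptoric} we verify (A1) for the four-dimensional toric code, with
$\ell$ proportional to $n$.

2. Condition (A2) does not involve distances. For instance, pair couplings
$J_{ij}S_i^zS_j^z$ are allowed if $\sum_j|J_{ij}|$ is uniformly small.

3. Suppose that each $S_\alpha$ is coupled to its own field, with form factor
$g$. Then $\int_0^\beta\Delta_{\alpha\alpha}=\|\nu^{-1/2}g\|^2$ and
$\Delta_{\alpha\alpha}(0)\le\frac12\|g\|^2+\beta^{-1}\|\nu^{-1/2}g\|^2$.
So (A3) holds for all $\beta\ge1$ if $\|g\|$ and $\|\nu^{-1/2}g\|$ are small.
This includes Ohmic and sub-Ohmic reservoirs. A common field is allowed if its
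correlations are summable as in (A3).

4. No constant below depends on the number of modes. The bounds on the reduced
equilibrium state and on $\Lambda_t$ therefore pass to any thermodynamic limit
of these finite-dimensional objects.

\medskip
In a graph of degree $q\geq1$, a vertex belongs to at most $(\e q)^s$ connected
sets of size $s$. Hence, by (A1)(a), every sufficiently large $\kappa\ge3$,
depending only on $a$, has the following properties. We fix such a $\kappa$.
\begin{itemize}
\item[(K1)] At most $\kappa$ checks lie within distance one of a site. There are
at most $\kappa^\ell$ qubits and at most $\kappa^\ell$ checks in all.
\item[(K2)] For $s\ge1$, at most $\kappa^s$ connected sets of $s$ checks meet a
given ball of radius $2a^2s$.
\item[(K3)] For $s\ge1$, a ball of radius $3a^2s$ contains at most $\kappa^s$
qubits.
\end{itemize}
Throughout the paper we assume (A1)--(A3), with
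\begin{equation}
\beta\ge100\log\kappa,\qquad \lambda\le\kappa^{-14\kappa},\qquad \ell\ge2\kappa .
\label{regime}
\end{equation}

\subsection{Equilibrium state of $\s+\rr$}

Let $\mm$ be the algebra of observables of $\s+\rr$, in the representation in
which the coupled equilibrium state is given by a unit vector,
$\omega(A)=\scalprod{\Omega}{A\Omega}$. The dynamics is
$A\mapsto\e^{\ii tL}A\e^{-\ii tL}$, where $L$ is the self-adjoint {\it Liouville
operator}. For all $A\in B(\h_\s)$ we have $A\Omega\in{\rm Dom}(L)$ and
\begin{equation}
L\Omega=0,\qquad LA\Omega=[H_\s+v,A]\Omega,\qquad
\|\e^{-\beta L/2}A\Omega\|=\|A^*\Omega\|.
\label{kms}
\end{equation}
These standard facts are recalled in Appendix \ref{appL}. We denote by $\rhobar$
the density matrix of the restriction of $\omega$ to $\s$. If $\rr$ is trivial,
then $\rhobar$ is the Gibbs state of $H_\s+v$.

\begin{theorem}[Peierls bound]
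\label{thm1}
Let $\delta=\kappa^{-22}$. For every set $C$ of checks,
$\omega(Q_C)\le\delta^{|C|}$.
\end{theorem}

\subsection{Effective dynamics of the logical qubits}

For each syndrome $\Gamma$ fix a Pauli string $T_\Gamma$ with
$\partial T_\Gamma=\Gamma$, taking $T_\emptyset=1$. Call a component {\it large}
if it has more than $\ell$ checks. By (A1)(b), the union $\sigma^+$ of the large
components of a syndrome $\sigma$ is again a syndrome. We define the {\it decoder}
\begin{equation}
R(\sigma)=T_{\sigma^+}\prod_\gamma R_\gamma,
\end{equation}
where $\gamma$ runs over the other components of $\sigma$, in a fixed order.
The operator $R(\sigma)$ maps $\hc$ onto ${\rm Ran}\,\Pi_\sigma$. Thus
$\varphi\otimes|\sigma\rangle\mapsto R(\sigma)\varphi$ identifies $\h_\s$ with
the tensor product of a logical factor $\hc$ and a syndrome factor. An operator
$O$ on the logical factor becomes the {\it dressed observable}
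\begin{equation}
\Obar=\sum_\sigma R(\sigma)\,O\,\Pi_\emptyset R(\sigma)^*,
\label{dressed}
\end{equation}
which commutes with $H_\s$. The decoder does not depend on $v$ or on $\rr$.

The channel $\Lambda_t$ on $\hc$ is defined as follows. In the state $\omega$,
replace the logical factor by the input, leaving the syndrome factor and $\rr$
untouched. Evolve $\s+\rr$ for a time $t$. Output the state of the logical
factor; equivalently, measure $\sigma$ and apply $R(\sigma)^*$.

\begin{theorem}[Lifetime of the memory]
\label{thm2}
For all operators $O$ on $\hc$ and all $t\in{\mathbb R}$, the following holds.

{\rm (1)} $\|L\Obar\Omega\|\le\kappa^{-\ell}\|O\|$.

{\rm (2)} $\|\Lambda_t-{\rm id}\|_\diamond\le2|t|\kappa^{-\ell}$.

{\rm (3)} If the initial state is a unit vector $B'\Omega$, with $B'$ in the
commutant of $\mm$, then the averages of $\Obar$ at times $t$ and $0$ satisfy
$$
|\langle\Obar\rangle_t-\langle\Obar\rangle_0|\le|t|\,\kappa^{-\ell}\,\|B'\|\,\|O\|.
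$$
\end{theorem}

\noindent{\bf Remarks.\ }
1. Point (1) bounds the width of the spectral measure of $L$ in the vector
$\Obar\Omega$. It takes the place of a bound on the imaginary parts of the
resonances near the origin.

2. The states in (3) are those bounded by a multiple of $\omega$. This multiple
may grow exponentially in $\ell$.

\medskip
Stability under perturbations can also be asked within Markovian models. Set
$\|A\|_{\rhobar}=(\Tr\,\rhobar A^*A)^{1/2}=\|A\Omega\|$ for $A\in B(\h_\s)$.

\begin{theorem}[Markovian dynamics]
\label{thm3}
Let $\Phi$ be a channel on $\s$ with $\Phi(\rhobar)=\rhobar$, whose Kraus
operators are linear combinations of Pauli strings with $|P|\le\ell/(2\kappa)$.
Then for all $m\ge0$,
$$
\|(\Phi^*)^m(\Obar)-\Obar\|_{\rhobar}\le2m\,\kappa^{-4\ell}\|O\|.
$$
\end{theorem}

\subsection{The four-dimensional toric code}

For this code, (A1) holds with $a=80$ and $\ell=\lfloor n/(16a)\rfloor$, for all
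large $n$. So Theorem \ref{thm2} gives \eqref{intro2}. Call a state of $\s$
{\it short-range} if it factorizes on every pair of observables whose supports
are at distance at least $n/4$. An example is a product state acted on by a
circuit of nearest-neighbour gates of depth less than $n/8$.

\begin{theorem}[Topological order]
\label{thm4}
For the four-dimensional toric code and $n$ large, every mixture $\rho'$ of
short-range states satisfies $\frac12\|\rhobar-\rho'\|_1\ge\frac1{15}$.
\end{theorem}

For $v=0$, topological order of this kind at positive temperature was obtained
by Hastings \cite{Ha}.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm1}}

We first show that the decoder responds locally to a Pauli string. We then
construct operators that remove excitations, and we insert them in the
energy--entropy inequality.

Let $\nb(P)$ be the set of checks within distance one of $\supp P$. Then
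$\partial P\subset\nb(P)$ and $|\nb(P)|\le\kappa|P|$.

\begin{lemma}[Locality of the decoder]
\label{local}
Let $P$ be a Pauli string, $\sigma$ a syndrome and $\tau=\sigma+\partial P$.
For $j\in\supp P$, let $1\le s_j\le\ell$ be an integer and let $D_j$ be the ball
of radius $2a^2s_j$ around $j$. Set $D=\bigcup_jD_j$. Suppose that, for each $j$,
the set $\sigma\cup\nb(P)$ contains no connected set of $s_j$ checks that meets
$D_j$. Then:

{\rm (1)} Each component of $\sigma$ or $\tau$ that meets $D_j$ has fewer than
$s_j$ checks. The components that do not meet $D$ are the same for $\sigma$ and
$\tau$.

{\rm (2)} Up to a phase, $R(\tau)^*PR(\sigma)$ is a product of checks located in
$D$.
\end{lemma}

\noindent{\it Proof.\ }
Both $\sigma$ and $\tau$ lie in $\sigma\cup\nb(P)$. A component with at least
$s_j$ checks that meets $D_j$ would contain a connected set of exactly $s_j$
checks that meets $D_j$. Also, $\sigma$ and $\tau$ differ only within distance
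one of $\supp P$, so the components at distance greater than two from $\supp P$
are common to both. This gives (1).

For (2), suppose first that $P$ acts on one qubit $j$. By (1),
$\sigma^+=\tau^+$. Pauli strings commute up to signs and square to the identity.
Hence $W=R(\tau)^*PR(\sigma)$ is, up to a phase, the product of $P$ and of the
$R_\gamma$, where $\gamma$ runs over the components of $\sigma$ and of $\tau$
that come within distance two of $j$. By (1) and (A1)(b), $W$ is supported within
distance $2+as_j\le2as_j$ of $j$. It commutes with all checks, so (A1)(c) gives
the claim.

In general, write $P=P_w\cdots P_1$ with single-qubit factors, and put
$\sigma_0=\sigma$, $\sigma_i=\sigma_{i-1}+\partial P_i$. Since
$\sigma_{i-1}\cup\nb(P_i)\subset\sigma\cup\nb(P)$, the single-qubit case applies
to each $R(\sigma_i)^*P_iR(\sigma_{i-1})$. The product of these operators is
$R(\tau)^*PR(\sigma)$. \hfill$\square$

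\medskip
\noindent{\bf The extremal set.\ }
Suppose that Theorem \ref{thm1} is false. Choose a set $C$ that maximizes
$\omega(Q_C)\delta^{-|C|}$. The maximum exceeds one, so $C\neq\emptyset$. With
$p=\omega(Q_C)$ and $b=\log(1/\delta)=22\log\kappa$, we have
\begin{equation}
\log(1/p)\le b|C|,\qquad
\omega(Q_{C'})\le p\,\delta^{|C'|-|C|}\quad\mbox{for all sets $C'$}.
\label{extremal}
\end{equation}

\noindent{\bf Removing excitations.\ }
For a syndrome $\sigma\supset C$, let $\Gamma(\sigma)$ be the union of those
components of $\sigma$ that meet $C$ or are large. By (A1)(b) it is a syndrome,
and $C\subset\Gamma(\sigma)\subset\sigma$. Define the sign $\chi(P,P')$ by
$PP'=\chi(P,P')P'P$. For each value $\Gamma$ taken by $\Gamma(\sigma)$, set
\begin{equation}
A_\Gamma=\sum_{\{\sigma\supset C:\ \Gamma(\sigma)=\Gamma\}}
\chi\big(T_\Gamma,R(\sigma)\big)\,T_\Gamma\Pi_\sigma .
\label{AGamma}
\end{equation}
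The $A_\Gamma^*A_\Gamma$ are mutually orthogonal projections with sum $Q_C$.
Since $T_\Gamma$ turns the syndrome $\sigma$ into $\sigma\setminus\Gamma$,
\begin{equation}
[H_\s,A_\Gamma]=-|\Gamma|A_\Gamma .
\label{lower}
\end{equation}
For a Pauli string $P$, we introduce
\begin{equation}
Y_P=\sum_\Gamma A_\Gamma^*[P,A_\Gamma]=\sum_\Gamma A_\Gamma^*PA_\Gamma-Q_CP .
\end{equation}
The last sum is block diagonal with respect to the projections
$A_\Gamma^*A_\Gamma$. Therefore
\begin{equation}
\|Y_P\|\le2,\qquad Y_P=Q_CY_P,\qquad Y_P\Pi_\sigma=\Pi_{\sigma+\partial P}Y_P .
\label{Yprop}
\end{equation}
We write $Y_\alpha$ for $Y_{S_\alpha}$.

\begin{proposition}[Energy--entropy balance]
\label{balance}
We have
\begin{equation}
\tfrac12\,p\,|C|\le\sum_P|\scalprod{\Omega}{Y_PB_P\Omega}|
+\sum_\alpha|\scalprod{\Omega}{Y_\alpha\phi_\alpha\Omega}| .
\label{bal}
\end{equation}
\end{proposition}

\noindent{\it Proof.\ }
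Put $p_\Gamma=\|A_\Gamma\Omega\|^2$, so that $\sum_\Gamma p_\Gamma=p$. If
$p_\Gamma>0$, Jensen's inequality for the spectral measure of $L$ in
$A_\Gamma\Omega$, together with \eqref{kms}, gives
$$
\exp\Big(-\frac{\beta}{p_\Gamma}\scalprod{A_\Gamma\Omega}{LA_\Gamma\Omega}\Big)
\le\frac{\|A_\Gamma^*\Omega\|^2}{p_\Gamma}\le\frac1{p_\Gamma}.
$$
Thus $p_\Gamma\log p_\Gamma\le\beta\scalprod{A_\Gamma\Omega}{LA_\Gamma\Omega}$,
and this also holds if $p_\Gamma=0$. We insert \eqref{kms} and \eqref{lower} and
sum over $\Gamma$. Denoting the right side of \eqref{bal} by $\cal E$, we get
\begin{equation}
\sum_\Gamma p_\Gamma\big(\beta|\Gamma|+\log p_\Gamma\big)\le\beta{\cal E}.
\label{bal2}
\end{equation}
Each $\Gamma$ is a disjoint union of connected sets that meet $C$ or have more
than $\ell$ checks. By (K1) and (K2),
$$
\sum_\Gamma\delta^{|\Gamma|}\le
\exp\Big(|C|\sum_{m\ge1}(\kappa\delta)^m+\kappa^\ell\sum_{m>\ell}(\kappa\delta)^m\Big)
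\le\e^{|C|}.
$$
The probabilities $q_\Gamma=p_\Gamma/p$ therefore satisfy
$\sum_\Gamma q_\Gamma\log(q_\Gamma\delta^{-|\Gamma|})\ge-|C|$, again by Jensen's
inequality. The left side of \eqref{bal2} equals
$$
p\sum_\Gamma q_\Gamma\Big[(\beta-b)|\Gamma|+\log(q_\Gamma\delta^{-|\Gamma|})+\log p\Big].
$$
By $|\Gamma|\ge|C|$ and \eqref{extremal}, this is at least $p|C|(\beta-2b-1)$.
Finally, $2b+1\le\beta/2$ by \eqref{regime}. \hfill$\square$

\medskip
\noindent{\bf The cost of the interaction.\ }
For each qubit $j$ define
\begin{equation}
s_j=\min\Big\{\ell,\Big\lfloor\frac{d(j,C)}{3a^2}\Big\rfloor\Big\},\qquad
u_j=\kappa^{-2s_j}.
\end{equation}
At most $|C|\kappa^{s+1}$ qubits have $s_j=s$. This follows from (K3) if
$s<\ell$, and from (K1) if $s=\ell$. Hence
\begin{equation}
\sum_ju_j\le|C|\sum_{s\ge0}\kappa^{1-s}\le2\kappa|C| .
\label{usum}
\end{equation}

\begin{proposition}
\label{cost}
Let $\theta=\delta^{-\kappa/2}=\kappa^{11\kappa}$. For every nontrivial Pauli
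string $P$ there is a projection $F_P\in B(\h_\s)$ such that $Y_P=Y_PF_P$ and
\begin{equation}
\|F_P\Omega\|\le\sqrt p\;\theta^{|P|}\sum_{j\in\supp P}u_j^2 .
\label{FP}
\end{equation}
\end{proposition}

\noindent{\it Proof.\ }
Let $D_j$ be the ball of radius $2a^2s_j$ around $j$. If $s_j\ge1$, call $\gamma$
a {\it $j$-set} if it is a connected set of $s_j$ checks that meets $D_j$. If
$s_j=0$, let the empty set be the only $j$-set. There are at most $\kappa^{s_j}$
such sets, by (K2). For $s_j\ge1$ we note that
\begin{equation}
\mbox{a connected set of at most $s_j$ checks that meets $D_j$ is disjoint from $C$,}
\label{disjoint}
\end{equation}
because its checks lie at distance less than $2a^2s_j+s_j\le d(j,C)$ from $j$.

Call a syndrome $\sigma$ {\it exceptional} if it contains
$(C\cup\gamma)\setminus\nb(P)$ for some $j\in\supp P$ and some $j$-set $\gamma$.
Let $F_P$ be the sum of the $\Pi_\sigma$ over the exceptional $\sigma$. By
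\eqref{disjoint}, the set $(C\cup\gamma)\setminus\nb(P)$ has at least
$|C|+s_j-\kappa|P|$ elements. So \eqref{extremal} yields
$$
\omega(F_P)\le p\,\delta^{-\kappa|P|}\sum_{j\in\supp P}(\kappa\delta)^{s_j}
\le p\,\theta^{2|P|}\sum_{j\in\supp P}u_j^4,
$$
which implies \eqref{FP}.

It remains to show that $Y_P\Pi_\sigma=0$ if $\sigma$ is not exceptional. Put
$\tau=\sigma+\partial P$. If $\sigma$ does not contain $C\setminus\nb(P)$, then
$\tau$ does not contain $C$, and $Y_P\Pi_\sigma=Q_C\Pi_\tau Y_P=0$ by
\eqref{Yprop}.

Assume now that $\sigma\supset C\setminus\nb(P)$. Since $\sigma$ is not
exceptional, every $j\in\supp P$ has $s_j\ge1$, and no $j$-set lies in
$\sigma\cup\nb(P)$. Thus Lemma \ref{local} applies. Moreover $\nb(P)$ is disjoint
from $C$, so both $\sigma$ and $\tau$ contain $C$. By point (1) of the lemma and
\eqref{disjoint}, a component of $\sigma$ or $\tau$ that meets $D$ is not large
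and does not meet $C$. The other components agree. It follows that
$$
\Gamma(\sigma)=\Gamma(\tau)=:\Gamma,\qquad\mbox{and $\Gamma$ has no check in $D$.}
$$
The string $T_\Gamma$ anticommutes only with the checks in $\Gamma$. By point (2)
of the lemma it commutes with $R(\tau)^*PR(\sigma)$, that is,
$$
\chi(T_\Gamma,R(\tau))\,\chi(T_\Gamma,P)=\chi(T_\Gamma,R(\sigma)).
$$
Consequently
$$
A_\Gamma P\Pi_\sigma=\chi(T_\Gamma,R(\tau))\,T_\Gamma P\Pi_\sigma
=\chi(T_\Gamma,R(\sigma))\,PT_\Gamma\Pi_\sigma=PA_\Gamma\Pi_\sigma .
$$
For $\Gamma'\ne\Gamma$, both $A_{\Gamma'}P\Pi_\sigma$ and $PA_{\Gamma'}\Pi_\sigma$
vanish. Hence $Y_P\Pi_\sigma=0$. \hfill$\square$

\medskip
We now estimate the right side of \eqref{bal}. Operators of $\rr$ commute with
those of $\s$, so
$\scalprod{\Omega}{Y_PB_P\Omega}=\scalprod{B_PQ_C\Omega}{Y_PF_P\Omega}$.
Since $\lambda\theta\le1$, Condition (A2) gives
$\sum_{\{P:\ j\in\supp P\}}\theta^{|P|}\|B_P\|\le\lambda\theta$. From \eqref{FP}
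and \eqref{usum} we obtain
\begin{equation}
\sum_P|\scalprod{\Omega}{Y_PB_P\Omega}|
\le2p\sum_P\|B_P\|\theta^{|P|}\sum_{j\in\supp P}u_j^2
\le4\kappa\lambda\theta\,p|C| .
\label{est1}
\end{equation}
For the field terms, put $u_\alpha=u_j$ if $S_\alpha$ acts on qubit $j$. Then
$\sum_\alpha u_\alpha\le6\kappa|C|$. We use \eqref{FP}, the Cauchy--Schwarz
inequality, Proposition \ref{field} of Appendix \ref{appL} and \eqref{extremal}:
\begin{align}
\sum_\alpha|\scalprod{\Omega}{Y_\alpha\phi_\alpha\Omega}|
&\le2\theta\sqrt p\,\sum_\alpha u_\alpha^2\|\phi_\alpha Q_C\Omega\|\nonumber\\
&\le2\theta\sqrt p\,\Big(\sum_\alpha u_\alpha^2\Big)^{1/2}
\Big(8\lambda^2p\Big[\sum_\alpha u_\alpha+b|C|\Big]\Big)^{1/2}\nonumber\\
&\le6\lambda\theta(6\kappa+b)\,p|C| .
\label{est2}
\end{align}
Relations \eqref{bal}, \eqref{est1} and \eqref{est2} give
$\frac12\le\lambda\theta(40\kappa+6b)\le172\,\kappa^{1-3\kappa}$. This is false
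for $\kappa\ge3$. The contradiction proves Theorem \ref{thm1}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm2}}

Let $F$ be the sum of the $\Pi_\sigma$ over those syndromes that contain at least
half of the checks of some connected set of $\ell$ checks.

\begin{proposition}
\label{bottleneck}
We have $\omega(F)\le\kappa^{-8\ell}$. If $|P|\le\ell/(2\kappa)$, then
$[P,\Obar]=[P,\Obar]F$ for every operator $O$ on $\hc$.
\end{proposition}

\noindent{\it Proof.\ }
There are at most $\kappa^{2\ell}$ connected sets of $\ell$ checks, and each has
$2^\ell$ subsets. By Theorem \ref{thm1},
$\omega(F)\le(2\kappa^2\delta^{1/2})^\ell\le\kappa^{-8\ell}$.

Let $F\Pi_\sigma=0$ and $\tau=\sigma+\partial P$. As $|\nb(P)|\le\ell/2$, the set
$\sigma\cup\nb(P)$ contains no connected set of $\ell$ checks. By Lemma
\ref{local} with $s_j=\ell$, the operator $R(\tau)^*PR(\sigma)$ acts on $\hc$ as
a phase $z$. Using \eqref{dressed}, we find that $P\Obar\Pi_\sigma$ and
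$\Obar P\Pi_\sigma$ both equal $zR(\tau)O\Pi_\emptyset R(\sigma)^*$.
\hfill$\square$

\medskip
We prove (1), more generally, for maps $O:\hc\to\hc\otimes{\mathbb C}^M$. Here
$\Obar$ is defined componentwise, and $L$ and $P$ act trivially on
${\mathbb C}^M$. We still have $\|\Obar\|=\|O\|$, and Proposition
\ref{bottleneck} applies to each component. Take $\|O\|=1$. Since $\Obar$ commutes
with $H_\s$, \eqref{kms} gives
$$
L\Obar\Omega=\sum_P[P,\Obar]B_P\Omega+\sum_\alpha[S_\alpha,\Obar]\phi_\alpha\Omega .
$$
Recall that $N\le\kappa^\ell$. By (A2) and Proposition \ref{bottleneck}, the terms
with $|P|\le\ell/(2\kappa)$ contribute at most
$2N\lambda\|F\Omega\|\le2\lambda\kappa^{-3\ell}$ to the norm. The remaining $P$
contribute at most $2N\lambda^{\ell/(2\kappa)}\le2\kappa^{-6\ell}$.

Next apply Proposition \ref{field} with a single weight equal to one. Since
$x(1+\log(1/x))\le2\sqrt x$ for $0<x\le1$, it gives
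$\|\phi_\alpha F\Omega\|\le4\lambda\,\omega(F)^{1/4}\le4\lambda\kappa^{-2\ell}$.
Proposition \ref{bottleneck} applies to $S_\alpha$ because $\ell\ge2\kappa$. So
the $3N$ field terms contribute at most $24\lambda\kappa^{-\ell}$. The three
bounds add up to less than $\kappa^{-\ell}$. This proves (1), and the spectral
theorem yields
\begin{equation}
\|\e^{\ii tL}\Obar\Omega-\Obar\Omega\|\le|t|\kappa^{-\ell}\|O\| .
\label{slow}
\end{equation}

To prove (2), let $\psi\in\hc\otimes{\cal K}$ be a unit vector, where $\cal K$ is
a finite-dimensional reference space. Define the isometry
$O\varphi=\psi\otimes\varphi$ from $\hc$ into $\hc\otimes{\cal K}\otimes\hc$. It
writes $\psi$ into the logical factor and $\cal K$, and moves the former logical
state into a spare copy of $\hc$. The state after writing is the unit vector
$\Psi=\Obar\Omega$, and the state at time $t$ is $\e^{-\ii tL}\Psi$. Their
restrictions to the logical factor and $\cal K$ are $|\psi\rangle\langle\psi|$
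and $(\Lambda_t\otimes{\rm id})(|\psi\rangle\langle\psi|)$. By \eqref{slow}, these
differ in trace norm by at most $2|t|\kappa^{-\ell}$. Taking the supremum over
$\psi$ gives (2).

For (3) we proceed as in \cite{MBS}. The operator $B'$ commutes with
$\e^{\ii tL}\Obar\e^{-\ii tL}$, and $L\Omega=0$. Therefore
$\langle\Obar\rangle_t=\scalprod{B'\Omega}{B'\e^{\ii tL}\Obar\Omega}$, and
\eqref{slow} gives the claim. \hfill$\square$

\subsection{Proof of Theorem \ref{thm3}}

Let $K_i$ be the Kraus operators. By Proposition \ref{bottleneck},
$\Obar K_i(1-F)=K_i\Obar(1-F)$. We multiply by $K_i^*$ and sum over $i$ to get
$(\Phi^*(\Obar)-\Obar)(1-F)=0$. Hence
$$
\|\Phi^*(\Obar)-\Obar\|_{\rhobar}\le2\|O\|\,\omega(F)^{1/2}\le2\kappa^{-4\ell}\|O\|.
$$
The inequality $\Phi^*(A)^*\Phi^*(A)\le\Phi^*(A^*A)$ and the invariance of
$\rhobar$ show that $\Phi^*$ is a contraction for $\|\cdot\|_{\rhobar}$. The
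result follows from a telescoping sum. \hfill$\square$

\subsection{Proof of Theorem \ref{thm4}}

We combine Proposition \ref{bottleneck} with the argument of \cite{BHV,Ha}. Let
$Z_1$ and $Z_2$ be the logical strings on two parallel planes at distance
$\lfloor n/2\rfloor$ (see Appendix \ref{apptoric}). They agree on $\hc$, and so
they define the same dressed observable
$\overline Z=\sum_\sigma\chi(Z_i,R(\sigma))Z_i\Pi_\sigma$. Set
$$
\widetilde Z_i=\sum_\sigma\Big(\prod_\gamma\chi(Z_i,R_\gamma)\Big)Z_i\Pi_\sigma ,
$$
where $\gamma$ runs over the components of $\sigma$ that are not large. A sign in
this product can be negative only if $R_\gamma$ touches the plane of $Z_i$. So by
(A1)(b), the product depends only on the checks within distance $a\ell+1$ of that
plane. Thus $\widetilde Z_i$ is supported within distance $a\ell+2\le n/16+2$ of
the plane, and for large $n$ the two supports are at distance at least $n/4$.
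The operators $\widetilde Z_1,\widetilde Z_2,\overline Z$ are self-adjoint
unitaries. They commute with $F$ and coincide on the range of $1-F$.

Let $\langle\cdot\rangle$ be a short-range state and put $x=\langle F\rangle$. Then
$$
\langle\widetilde Z_1\rangle\langle\widetilde Z_2\rangle
=\langle\widetilde Z_1\widetilde Z_2\rangle\ge1-2x .
$$
It follows that $|\langle\widetilde Z_1\rangle|\ge1-2x$ and
$|\langle\overline Z\rangle|\ge1-4x$. The same argument applies to a dressed
logical operator $\overline X$ that anticommutes with $\overline Z$. As
$\langle\overline X\rangle^2+\langle\overline Z\rangle^2\le1$, we obtain
$x\ge(1-2^{-1/2})/4>1/14$. By linearity, $\Tr\,\rho'F>1/14$ for every mixture
$\rho'$ of short-range states. On the other hand,
$\Tr\,\rhobar F\le\kappa^{-8\ell}$. \hfill$\square$

\appendix

\section{The four-dimensional toric code and Condition (A1)}
\label{apptoric}

Consider the cubic cell complex on $({\mathbb Z}/n{\mathbb Z})^4$, with one qubit
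on each two-dimensional face $f$. The checks are
$$
G_e=\prod_{f\supset e}S_f^x\quad\mbox{for each edge $e$},\qquad
G_q=\prod_{f\subset q}S_f^z\quad\mbox{for each three-cell $q$}.
$$
The sites are the vertices, and two sites are neighbours if their distance in
the maximum norm is one. Each cell is located at its lowest corner. Every site
has 80 neighbours and carries six qubits and eight checks. Thus (A1)(a) holds
with $a=80$ and $\ell=\lfloor n/(16a)\rfloor$, for large $n$.

The edges of a syndrome form a one-cycle modulo two, and its three-cells form a
one-cycle of the dual lattice. Edges with a common vertex are adjacent checks,
and so are three-cells in a common four-cell. Hence each component $\gamma$ of a
syndrome also consists of a cycle and a dual cycle. If $|\gamma|\le\ell$, each of
the two lies in a rectangular box, of the lattice or of its dual, with sides at
most $|\gamma|+1<n$. Boxes are contractible, so both cycles bound surfaces in
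their boxes. Let $R_\gamma$ be the product of $S^z$ over the first surface and
$S^x$ over the second, up to a phase. It is supported within distance
$|\gamma|+3\le a|\gamma|$ of each check of $\gamma$. This shows (A1)(b).

If $\partial P=\emptyset$, then the $S^z$ part of $P$ is a two-cycle and its
$S^x$ part is a dual two-cycle. Suppose that $P$ is supported in a ball of radius
$r\le2a\ell\le n/8$. Both cycles then lie in boxes with sides at most $2r+2<n$,
and they are boundaries there. So $P$ is, up to a phase, a product of checks
within distance $r+2\le ar$ of the centre. This shows (A1)(c).

The product of $S^z$ over a coordinate plane is a logical operator. So is the
product of $S^x$ over a complementary plane of the dual lattice. The two share
one qubit, and hence they anticommute. Translating a plane multiplies the
corresponding operator by checks.

\section{The operator $L$ and the field operators}
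\label{appL}

In case (I), let $L_0$, $\Omega_0$ and $J$ be the Liouville operator, the KMS
vector and the modular conjugation of the uncoupled system. Since $v$ is bounded,
Araki's perturbation theory applies (\cite[Section 5.4]{BR}, \cite{DJP}). It
states that the normalized vector $\Omega\propto\e^{-\beta(L_0+v)/2}\Omega_0$
defines a $\beta$-KMS state of the coupled dynamics, that $L=L_0+v-JvJ$ implements
this dynamics and annihilates $\Omega$, and that $\e^{-\beta L}$ is the modular
operator of $\Omega$. An operator $A\in B(\h_\s)$ lies in the domain of the
generator of the dynamics, which maps it to $\ii[H_\s+v,A]$. This gives
\eqref{kms}.

In case (II), $v$ is infinitesimally bounded relative to $H_\rr$, and
$Z=\Tr\,\e^{-\beta H}$ is finite. The algebra $\mm$ acts by left multiplication
on the Hilbert--Schmidt operators, $\Omega=Z^{-1/2}\e^{-\beta H/2}$, and
$\e^{\ii tL}X=\e^{\ii tH}X\e^{-\ii tH}$. Operators $A\in B(\h_\s)$ preserve the
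domain of $H$, and $H\Omega$ is Hilbert--Schmidt, so
$LA\Omega=[H_\s+v,A]\Omega$. Finally, $\e^{-\beta L/2}A\Omega=\Omega A$ has the
same norm as $A^*\Omega$.

\begin{proposition}
\label{field}
Let $Q\in B(\h_\s)$ be a projection with $p=\omega(Q)>0$, and let
$0\le u_\alpha\le1$. Then
$$
\sum_\alpha u_\alpha^2\|\phi_\alpha Q\Omega\|^2
\le8\lambda^2p\Big(\sum_\alpha u_\alpha+\log\frac1p\Big).
$$
\end{proposition}

\noindent{\it Proof.\ }
Only case (II) needs a proof. The $\phi_\alpha$ commute, since the $g_{\alpha m}$
are real. We first show that for real $t_\alpha$,
\begin{equation}
\omega\big(\e^{\sum_\alpha t_\alpha\phi_\alpha}\big)
\le\exp\Big(\lambda\sum_\alpha|t_\alpha|+\frac{\lambda^2}2\sum_\alpha t_\alpha^2\Big).
\label{subgauss}
\end{equation}
Let $\varphi_\alpha(s)$, $0\le s\le\beta$, be the centred Gaussian process with
covariance $\Delta_{\alpha\alpha'}(|s-s'|)$. Put
$X=\sum_\alpha t_\alpha\varphi_\alpha(0)$ and $Z_\rr=\Tr\,\e^{-\beta H_\rr}$. The
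Feynman--Kac formula for oscillators \cite{Si} reads
$$
Z\,\omega\big(\e^{\sum_\alpha t_\alpha\phi_\alpha}\big)
=Z_\rr\,{\mathbb E}\big[\e^X{\cal G}(\varphi)\big],
$$
where, with $\cal T$ denoting time ordering,
$$
{\cal G}(\varphi)=\Tr_\s\,{\cal T}\exp\Big(-\int_0^\beta
\Big[H_\s+\sum_PB_PP+\sum_\alpha S_\alpha\varphi_\alpha(s)\Big]\dd s\Big).
$$
The Gaussian shift formula gives
$$
{\mathbb E}\big[\e^X{\cal G}(\varphi)\big]
=\e^{{\mathbb E}X^2/2}\,{\mathbb E}\big[{\cal G}(\varphi+h)\big],\qquad
h_\alpha(s)=\sum_{\alpha'}\Delta_{\alpha\alpha'}(s)t_{\alpha'} .
$$
Set $W(s)=\sum_\alpha h_\alpha(s)S_\alpha$. We expand in this bounded perturbation
and use the Feynman--Kac formula again. Then
$Z_\rr\,{\mathbb E}[{\cal G}(\varphi+h)]$ equals
$$
\sum_{m\ge0}(-1)^m\int_{0<s_1<\dots<s_m<\beta}
\Tr\Big[\e^{-(\beta-s_m)H}W(s_m)\cdots\e^{-(s_2-s_1)H}W(s_1)\e^{-s_1H}\Big]\dd^ms .
$$
By H\"older's inequality for Schatten norms, each trace is at most
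$Z\prod_i\|W(s_i)\|$ in modulus. So the series is bounded by
$Z\exp\int_0^\beta\|W(s)\|\dd s$. The matrix $\Delta(s)$ is symmetric, and (A3)
gives $\int_0^\beta\|W(s)\|\dd s\le\lambda\sum_\alpha|t_\alpha|$ and
${\mathbb E}X^2\le\lambda^2\sum_\alpha t_\alpha^2$. This proves \eqref{subgauss}.

Now take $t_\alpha=u_\alpha\xi_\alpha/(2\lambda)$ in \eqref{subgauss}, with
independent standard normal variables $\xi_\alpha$, and average. With
$U=(8\lambda^2)^{-1}\sum_\alpha u_\alpha^2\phi_\alpha^2$, we get
$$
\omega(\e^U)\le\exp\sum_\alpha f(u_\alpha),\qquad
f(u)=\log{\mathbb E}\,\e^{u|\xi|/2+u^2\xi^2/8}.
$$
The function $f$ is convex and $f(0)=0$. The inequality
$|\xi|/2\le1/2+\xi^2/8$ shows that $f(1)\le(1+\log2)/2<1$. Hence $f(u)\le u$ on
$[0,1]$. Since $Q$ commutes with $U$, Jensen's inequality in the state
$p^{-1}\omega(Q\,\cdot\,Q)$ yields
$$
\frac{\omega(QU)}p\le\log\frac{\omega(Q\e^U)}p\le\sum_\alpha u_\alpha+\log\frac1p .
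$$
This is the asserted bound. \hfill$\square$

\end{document}
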